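# Bounded orbits on submanifolds: a necessary and sufficient condition for winning

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an analytic family of diagonal trajectories in the space of unimodular lattices. We prove that the bounded trajectories form a hyperplane absolute winning set, for every initial lattice, if and only if no open subfamily contracts a common decomposable multivector. We also prove a finitely smooth version, and a criterion for an individual lattice. It follows that weighted badly approximable matrices are winning on every weakly non-planar analytic manifold, and weighted badly approximable vectors on every sufficiently smooth nondegenerate manifold. On irreducible higher rank locally symmetric spaces of finite volume, bounded geodesics are winning in every analytic family no open part of which points into an open Tits hemisphere.

## 1. Introduction

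Hyperplane absolute winning (HAW) sets [BFKRW] are winning for Schmidt's game, have full Hausdorff dimension in every open set, and are stable under countable intersections.

### Known results

Guan and Wu [GW] conjectured that, at every point of a finite-volume locally symmetric space of noncompact type, the directions of bounded geodesic rays form an HAW set. They proved this for lattices commensurable with $\mathrm{SL}_3(\mathbb Z)$. Wu [W2] has since proved their conjecture, and the conjecture of An–Guan–Kleinbock [AGK] that bounded orbits of diagonalizable flows are HAW. He also proved that weighted badly approximable matrices are HAW [W1]. In these theorems the parameter ranges over the whole sphere, the whole space, or a whole horospherical group.

The problem on submanifolds goes back to Davenport, and has been solved only for special classes.

- Weighted badly approximable *vectors* are winning on $C^2$ nondegenerate planar curves [ABV] and on analytic nondegenerate curves [BNY2].
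- Datta and Shao [DS] proved that they are HAW on analytic nondegenerate manifolds, and on affine subspaces satisfying an almost optimal Diophantine condition. The finitely smooth case is recorded as open in [Z].
- Khalil [Kh] proved winning on a special class of expanding curves in homogeneous spaces.

We treat arbitrary analytic families.

### New results

Let $X_n=\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$, and let $U\subset\mathbb R^d$ be open and connected. Let $\phi:U\to \mathrm{SL}_n(\mathbb R)$, and let $a$ map $U$ to the traceless diagonal matrices. Put
$$\Phi_t(s)=e^{ta(s)}\phi(s),\qquad \mathcal B(x)=\{s\in U:\{\Phi_t(s)x\}_{t\ge0}\text{ is bounded in }X_n\}.$$
A vector $w$ in a representation is *contracted on* $U'$ if $\Phi_t(s)w\to0$ for every $s\in U'$.

**Theorem A.** *If $a$ and $\phi$ are analytic, the following are equivalent.*

1. *$\mathcal B(x)$ is HAW on $U$ for every $x\in X_n$.*
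2. *$\mathcal B(x)$ is dense in $U$ for every $x\in X_n$.*
3. *No nonzero decomposable vector of $\bigwedge\mathbb R^n$ is contracted on a nonempty open set.*

*If $a$ is constant, "dense" may be replaced by "nonempty", and (3) need only be checked on $U$ itself.*

For constant $a$, condition (3) is a form of P. Yang's condition for non-escape of mass [Y].

Let $\pi_0$ and $\pi_+$ be the projections onto the zero and the positive eigenspaces of $a$ in a representation. Put
$$J_\ell(s)w=\big(\pi_0\phi(s)w,\ (\partial^\beta\pi_+\phi(s)w)_{|\beta|\le\ell}\big).$$

**Theorem B.** *Let $a$ be constant and $\ell\ge1$. There is $N=N(n,a,\ell)$ with the following property. If $\phi$ is $C^N$ and $J_\ell(s)w\ne0$ for all $s\in U$ and all nonzero decomposable $w\in\bigwedge\mathbb R^n$, then $\mathcal B(x)$ is HAW for every $x$.*

When (3) fails, the answer depends on the lattice. For a rational subspace $E$, let $w_E$ be the wedge of a basis of its integer points, with $w_{\{0\}}=1$.

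**Theorem C.** *Let $a$ be constant, $\phi$ analytic, and $B\subset U$ a closed ball. Put*
$$\tau=\liminf_{t\to\infty}\frac1t\log\ \inf_E\ \sup_{s\in B}\|\Phi_t(s)w_E\|,$$
*where $E$ runs over the proper nonzero rational subspaces of $\mathbb R^n$. If $\tau>0$, then $\mathcal B(\mathbb Z^n)$ is HAW. If $\tau<0$, it is empty.*

For the Diophantine consequences, let $n=p+q$ and $a=\mathrm{diag}(\mathbf r,-\mathbf r')$, where $\mathbf r\in\mathbb R^p$ and $\mathbf r'\in\mathbb R^q$ are positive probability vectors. For a $p\times q$ matrix $Y$ put $u_Y=\left(\begin{smallmatrix}I&Y\\0&I\end{smallmatrix}\right)$. By the Dani correspondence [K1], $Y$ lies in the set $\mathbf{Bad}(\mathbf r,\mathbf r')$ of weighted badly approximable matrices exactly when $\{e^{ta}u_Y\mathbb Z^n\}_{t\ge0}$ is bounded. It is *singular* when this trajectory diverges.

For each real $p$-dimensional subspace $E\subset\mathbb R^n$, let $D_E(Y)$ be the determinant of $(I\ Y)|_E$ in some basis. A family $Y(s)$ is *weakly non-planar* [BKM] if no $D_E(Y(s))$ vanishes identically.

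**Corollary D.** *Let $Y:U\to\mathbb R^{p\times q}$. The set $Y^{-1}(\mathbf{Bad}(\mathbf r,\mathbf r'))$ is HAW in each of the following cases.*

1. *$Y$ is analytic and weakly non-planar.*
2. *$Y$ is $C^N$, with $N$ as in Theorem B, and every $D_E\circ Y$ has nonzero $\ell$-jet at every point. For $p=1$ or $q=1$ this is $\ell$-nondegeneracy.*
3. *The weights are equal, $Y$ is analytic, and its image lies in no constraining pencil of [ABRS], that is, in no set $\{Y:\dim (I\ Y)E<\frac pn\dim E\}$ with $E\subset\mathbb R^n$ a subspace.*
4. *$Y$ is analytic, the Zariski closure of its image is defined over $\mathbb Q$, and at least one $Y(s)$ is not singular.*

**Corollary E.** *Let $\mathcal M$ be an irreducible finite-volume locally symmetric space of noncompact type which is arithmetic, as is automatic in rank at least two. Let $v(s)$, $s\in U$, be an analytic family of unit tangent vectors of its universal cover. Suppose that no nonempty open subfamily has all its endpoints at infinity in one open Tits ball of radius $\pi/2$. Then the set of $s$ whose geodesic ray is bounded in $\mathcal M$ is HAW.*

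Corollary D(1) contains the theorem of [W1] for positive weights, and the nondegenerate theorem of [DS]. Corollary E contains the arithmetic case of the Guan–Wu conjecture. We do not treat non-arithmetic lattices, and we do not optimize $N$.

### Method

A *relation* is, roughly, a rational space of linear forms on the Lie algebra that has small covolume and nearly annihilates the velocity of $\Phi_t$. Similar quantities occur in the linearization method [DM, LMMS].

Every short integer vector yields a relation. The Plücker vector of a relation is itself a short vector, so it yields another relation. This closes a downward induction on covolume: along a well-chosen sequence of nested balls, all relations are inherited from the first ball. Each time $t$ then needs attention only near a bounded number of scales. The hypotheses of the theorems ensure that each scale is shared by few times.

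## 2. Tools

Fix a nonzero, compactly supported, Ahlfors regular and absolutely decaying measure $\mu$ on $\mathbb R^d$, with support $\mathcal K$. This means that small balls $B(s,r)$ with $s\in\mathcal K$ have measure comparable to a fixed power of $r$, and that the $\varepsilon r$-neighbourhood of any hyperplane carries a proportion $O(\varepsilon^\alpha)$ of this measure, for some $\alpha>0$.

By [BNY1, Proposition 11], a Borel set meeting every such $\mathcal K$ is HAW. Apply this to $\mathcal B(x)\cup(\mathbb R^d\setminus U)$. **It therefore suffices to show that $\mathcal B(x)$ meets $\mathcal K$ whenever $U$ does.**

A nonzero analytic function on a connected open set $U'$ meeting $\mathcal K$ cannot vanish on all of $\mathcal K\cap U'$. Indeed, decay would force its gradient to vanish there, and then, inductively, all its derivatives.

In Sections 2–4, constants may depend on $\mu$ and on dimensions and degrees, but not on individual polynomials. We decrease $\alpha>0$ when necessary.

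### Cubes and tests

By [KRS], there are nested finite Borel partitions $\mathcal P_k$ of $\mathcal K$ and $0<c<1$ such that each *cube* $P\in\mathcal P_k$ has a centre $x_P\in P$ with
$$\mathcal K\cap B(x_P,ce^{-k})\subset P\subset B(x_P,c^{-1}e^{-k}).$$
(Use the ratio $e^{-2}$ and repeat each partition.) We call $k$ the *generation*. The closed balls $B_P=B(x_P,4c^{-1}e^{-k})$ are nested along chains of cubes, and $\mu(B_P)\ll\mu(P)$.

A *test* at $P\in\mathcal P_j$ has a *depth* $\Delta\ge1$ and forbids some descendants of $P$ of generation $j+\Delta$. Its *cost* $\omega$ is the proportion of $\mu(P)$ that they carry. The following is a standard potential argument.

**Lemma 1.** *Let $\eta>0$. Suppose that $\sum\omega e^{\eta\Delta}\le\eta$ at every cube inside a root cube $P_*$, the sum being over the tests at that cube. Then some infinite chain starting at $P_*$ contains no forbidden cube.*

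*Proof.* For $P\in\mathcal P_k$ put
$$\Psi(P)=\sum e^{\eta(j+\Delta-k)}\,\frac{\mu(P\cap\text{forbidden set})}{\mu(P)},$$
summing over the tests at strict ancestors, of generation $j$, with $j+\Delta\ge k$. Then $\Psi(P_*)=0$. If $\Psi(P)<1$, the mean of $\Psi$ over the children of $P$ is at most $e^{-\eta}(\Psi(P)+\eta)<1$. So we can keep $\Psi<1$ along a chain. A forbidden cube has $\Psi\ge1$. ∎

### Polynomials

Let $\psi$ be a vector-valued polynomial of bounded degree, and write $|\psi|_B=\sup_B\|\psi\|$. Let $\nu$ be either $\mu$ or Lebesgue measure. For small balls centred on $\operatorname{supp}\nu$,
$$\nu\{s\in B:\|\psi(s)\|<\varepsilon|\psi|_B\}\ll\varepsilon^\alpha\nu(B).\tag{1}$$
This is standard (compare [KLW, §7]), and follows by induction on the degree. Rescale so that $B$ is a unit ball and $\psi$ is scalar with $|\psi|_B=1$. If $|\nabla\psi|_B\le1/4$, then $|\psi|\ge1/2$ on $B$. Otherwise use the induction hypothesis to discard the points where $\|\nabla\psi\|<\varepsilon^{1/4}$. Cover the rest of the support in $B$, with bounded overlap, by balls of radius $\varepsilon^{1/2}$ centred there. In each of these, $|\psi|<\varepsilon$ only within $O(\varepsilon^{3/4})$ of a hyperplane, and decay applies.

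We use three consequences of (1) and of the equivalence of norms on polynomials.

**(P1)** A bound for $\|\psi\|$ on half of $B$, in Lebesgue measure, holds on all of $B$ up to a constant. For boundedly many polynomials, there is a point of $B$ where all their norms are comparable to their suprema.

For the balls $B_k$ of a chain, write $|\psi|_k=|\psi|_{B_k}$.

**(P2)** For $j\le k$ we have $|\psi|_j\le e^{C(k-j)}|\psi|_k$. Also $|\nabla\psi|_k\ll e^k|\psi|_k$.

Say that $\psi\neq0$ *moves at $k$* if $|\psi|_k\ge2\inf_{B_k}\|\psi\|$. The mean value theorem and (P2) then give
$$|\nabla\psi|_k\gg e^k|\psi|_k,\qquad |\psi|_j\gg e^{k-j}|\psi|_k\quad(j\le k).\tag{2}$$

**(P3)** Suppose $|\psi|_j>2b$ and $|\psi|_k\le b$. At the last index $i\in[j,k)$ with $|\psi|_i>2b$, the polynomial moves and $|\psi|_i\ll b$.

### Quantitative nondivergence

Let $A(s)$ be a polynomial family of injective linear maps on $\mathbb R^m$, acting also on exterior powers. Suppose $|Aw_W|_B\ge b^{\dim W}$ for all rational $W$. Then
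$$\nu\{s\in B:\|A(s)v\|<\varepsilon b\text{ for some }v\in\mathbb Z^m\setminus\{0\}\}\ll\varepsilon^\alpha\nu(B).\tag{3}$$
This is [K2, Theorem 2.2] applied to $b^{-1}(A^TA)^{1/2}$. Its hypotheses hold by (1).

**Lemma 2.** *For any such family $A$ and any $b>0$, with no assumption on covolumes, there is a rational subspace $F_1$ with $|Aw_{F_1}|_B\le b^{\dim F_1}$ and*
$$\mu\{s\in B:\|A(s)v\|<\varepsilon b\text{ for some }v\in\mathbb Z^m\setminus F_1\}\ll\varepsilon^\alpha\mu(B).$$

*Proof.* Let $F_1$ minimize $|Aw_F|_B/b^{\dim F}$, allowing $F=0$. On $\mathbb R^m/F_1$ put $A'\bar v=A(v\wedge w_{F_1})/|Aw_{F_1}|_B$, so that $\|A'\bar v\|\le\|Av\|$. If $F\supset F_1$ and $i=\dim F/F_1\ge1$, then
$$\|A'w_{F/F_1}\|=\|Aw_F\|\,\|Aw_{F_1}\|^{i-1}\big/|Aw_{F_1}|_B^{\,i}.$$
By (P1) and minimality, the supremum of this is $\gg b^i$. Apply (3) to $A'$. ∎

## 3. Relations and critical scales

Fix a polynomial map $\Phi:\mathbb R^d\to\mathrm{SL}_n(\mathbb R)$ of bounded degree, and a *base cube* of generation $k_0$. Its ball is the *base ball*. Put
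$$\mathfrak g=\mathfrak{sl}_n(\mathbb R),\qquad \xi_i=\Phi^{-1}\partial_i\Phi,\qquad V=\textstyle\bigwedge\mathbb R^n\oplus\bigwedge\mathfrak g^*.$$
These spaces carry their natural integer lattices and Euclidean norms. Write $\|u\|_s=\|\Phi(s)u\|$, and define
$$\delta_su=\begin{cases}(u(\xi_i(s)))_{i\le d},&u\in\mathfrak g^*,\\ (\Phi(s)\xi_i(s)u)_{i\le d}=\nabla(\Phi u)(s),&u\in V,\end{cases}\qquad A_\rho(s)u=(\Phi(s)u,\ e^{-\rho}\delta_su).$$
Here $\mathfrak g^*$ and $V$ are regarded as two separate spaces.

Let $Z$ be either of them. A rational subspace $W\subset Z$ is a **$(\rho,L)$-relation on $B$** if $|A_\rho w_W|_B\le e^L$. This property persists when $\rho$ or $L$ increases.

For integers $\rho\ge k_0$ and $L\geq 1$, let $S_Z(\rho,L)$ be the sum of all $(\rho,L)$-relations on the base ball. A *jump* of $S_Z(\cdot,L)$ is a $\rho$ with $S_Z(\rho,L)\ne S_Z(\rho+1,L)$. There are at most $\dim Z$ jumps.

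Put
$$m(B)=\min_{E\ne0}|\Phi w_E|_B^{1/\dim E}\le1,$$
the minimum being over rational subspaces of $\mathbb R^n$. A ball is *$L$-thick* if $m(B)\ge e^{-L/2}$. A point $s$ is *$L$-thick* if $\Phi(s)\mathbb Z^n$ has no nonzero vector shorter than $e^{-L}$. We take $L$ large enough that, by (3), at least half of any $L$-thick ball consists of $L$-thick points.

**Lemma 3.** *There is an integer $C_1\ge1$ with the following properties.*

(a) *Let $W$ be a sum of $(\rho,L)$-relations on $B$, and let $s\in B$ be $L$-thick. Then $W$ is spanned by integer vectors with $\|A_\rho(s)u\|\le e^{C_1L}$, and*
$$\|\delta_su\|\le e^{\rho+C_1L}\|u\|_s\quad\text{for all }u\in W.$$

(b) *Let $B$ be an $L$-thick ball of generation $k$, and let $w\in V_{\mathbb Z}$ satisfy $|\Phi w|_B\le e^L$. Then*
$$F_w=\{X\in\mathfrak g:Xw=0\}^\perp\subset\mathfrak g^*$$
*is a $(k,C_1L)$-relation on $B$.*

(c) *Let $B$ be $L$-thick, and let $F\subset\mathfrak g^*$ be a sum of $(\rho,L)$-relations on $B$. Then $V_F=\{v\in V:F_v\subset F\}$ is a $(\rho,C_1L)$-relation on $B$.*

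*Proof.* Let $s$ be $L$-thick. By reduction theory there is $\gamma\in\mathrm{SL}_n(\mathbb Z)$ with $\|(\Phi(s)\gamma)^{\pm1}\|\le e^{CL}$. All our constructions are equivariant. So, when estimating at $s$, we may replace $\Phi$ by $\Phi\gamma$ and assume that $\|\cdot\|_s$ and $\|\cdot\|$ agree up to a factor $e^{CL}$. We call this *reducing at $s$*.

(a) Nonzero integer vectors have $A_\rho(s)$-norm at least $e^{-CL}$. Minkowski's second theorem, applied to each summand, gives the spanning vectors. Hadamard's inequality then gives $\|A_\rho(s)w_W\|\le e^{CL}$, while $\|w_W\|_s\ge e^{-CL}$. The ratio of these covolumes is the product of the singular values of $A_\rho(s)$ on $(W,\|\cdot\|_s)$. Each singular value is at least $1$, so each is at most $e^{2CL}$.

(b) The space $F_w$ is spanned by the coordinate functions of $X\mapsto Xw$. After reduction, these are integer forms of size at most $e^{CL}$. Their values at $\xi_i(s)$ are at most $e^{k+CL}$, because $|\nabla\Phi w|_B\ll e^{k+L}$. Apply Hadamard's inequality at every thick point, and then (P1).

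(c) The space $V_F$ consists of the vectors killed by $F^\perp\subset\mathfrak g$. By (a) and Cramer's rule, after reduction it is spanned by integer vectors $v$ of size at most $e^{CL}$. The coordinate functions of $X\mapsto Xv$ belong to $F$, so (a) gives $\|\xi_i(s)v\|\le e^{\rho+CL}$. Conclude as in (b). ∎

Put $C_2=2C_1+1$.

**Definition.** An integer $k\ge k_0$ is **$L$-critical** if $k<k_0+C_2L$, or if
$$S_V(k,L)\not\subset S_V(k-C_2L,\,2L).$$

In the second case $S_V(\cdot,L)$ has a jump in $[k-C_2L,k)$. Hence the $L$-critical integers are covered by $N_0=\dim V+1$ intervals, each consisting of $C_2L$ consecutive integers.

## 4. The main construction

Let $0<\theta<1$ and $k_t=\lfloor\theta t\rfloor$. Fix a large integer $t_0$ and a root cube $P_*$ of generation $k_{t_0}$. For $s\in P_*$, let $P_t(s)$ be the cube of generation $k_t$ containing $s$.

**Theorem 4.** *For each integer $t\ge t_0$ and each cube $P\subset P_*$ of generation $k_t$, let $\Phi_{t,P}$ be a polynomial map into $\mathrm{SL}_n(\mathbb R)$ with base cube $P$. Assume that the degrees are bounded and that:*

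**(H1)** *$m(B_P)\ge c_0>0$ for every $\Phi_{t,P}$.*

**(H2)** *Uniformly in $s\in P_*$, in $k$, and in large $L$, there are $O(L)$ times $t$ for which $k$ is $L$-critical for $\Phi_{t,P_t(s)}$.*

*Then there is a chain $(P^k)$, shrinking to a point $s\in\mathcal K$, such that the lattices $\Phi_{t,P^{k_t}}(s)\mathbb Z^n$ form a bounded set.*

*Proof.* Put $C_3=n^2(2C_1+2)$ and $\kappa=1/(8N_0)$. We choose integers $Q$, then $R\geq 2C_3$, and finally $L_0$. The requirements on $Q$ and $R$ appear below and do not involve $L_0$.

### Step 1. Choosing the chain

Fix one of the maps, with its base cube of generation $k_0$. Call $j\ge k_0$ *$L$-active* if some $k$ with $|k-j|\le RL$ is $L'$-critical for some $L'\in[L,RL]$. For every $L\ge L_0$, and every subcube $P$ of the base cube whose generation is $L$-active, we issue the following tests.

**Test I.** This is issued if $B_P$ is $L_0$-thick, once for each $\rho$ that is a jump of some $S_{\mathfrak g^*}(\cdot,L')$ with $L'\le QL$. It has depth $2C_3L$. It forbids $P'$ if some $(\rho,2L)$-relation $F\subset\mathfrak g^*$ on $B_{P'}$ lies in no $(\rho,C_3L)$-relation on $B_P$.

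**Test II.** This is issued only for $L=L_0$, and has depth $RL_0$. It forbids $P'$ if $m(B_{P'})<e^{-\kappa L_0}m(B_P)$.

To estimate the cost of Test I, apply Lemma 2 to $A_\rho$ on $B_P$, with $b=e^{(2C_1+2)L}$ and $\varepsilon=e^{-L}$. The resulting $F_1$ is a $(\rho,C_3L)$-relation on $B_P$. If $F$ causes $P'$ to be forbidden, then $F\not\subset F_1$. By Lemma 3(a), each $s\in P'$ either is not $2L$-thick, or admits an integer $f\notin F_1$ with $\|A_\rho(s)f\|\le e^{2C_1L}$. By (3) and Lemma 2, the cost is $O(e^{-\alpha L})$.

If Test II forbids $P'$, Minkowski's theorem gives, at each point of $P'$, a nonzero lattice vector of length $\ll e^{-\kappa L_0}m(B_P)$. By (3), the cost is $O(e^{-\alpha\kappa L_0})$.

Now issue the tests for all the maps together. Fix a cube $P$ and a level $L$. By (H2) with $s=x_P$, the generation of $P$ is $L$-active for $O_R(L^3)$ times $t$. Each time contributes $O_Q(L)$ tests, of depth at most $RL$. With $\eta=\alpha\kappa/(2R)$ we obtain
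$$\sum\omega e^{\eta\Delta}\ll_{Q,R}\sum_{L\ge L_0}L^4e^{-\alpha\kappa L/2}.$$
The left side is therefore at most $\eta$ if $L_0$ is large. Lemma 1 gives a chain passing all the tests. Let $B_k$ be its balls.

Fix $t$, and write $\Phi=\Phi_{t,P^{k_t}}$ and $k_0=k_t$. We shall prove that
$$m(B_k)\ge e^{-L_0/4}\qquad(k\ge k_0).\tag{4}$$
Letting $k\to\infty$ and using Mahler's criterion then proves the theorem.

Suppose that (4) first fails at $k_1$. For large $L_0$, (H1) and (P2) show that $B_{k_0},\dots,B_{k_1}$ are all $L_0$-thick. Consider the statement

> $T(L)$: For $k_0\le k\le k_1$ and $\rho\ge k_0$, every $(\rho,L)$-relation $F\subset\mathfrak g^*$ on $B_k$ is contained in $S_{\mathfrak g^*}(\rho,QL)$.

### Step 2. Short vectors move only at critical scales

*Let $L\ge L_0$ and assume $T(C_1L)$. If $w\in V_{\mathbb Z}$ satisfies $|\Phi w|_k\le e^L$, and $\Phi w$ moves at $k\in[k_0,k_1]$, then $k$ is $C_1^2QL$-critical.*

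Put $L'=C_1^2QL$. By Lemma 3(b) and $T(C_1L)$, we have $F_w\subset S_{\mathfrak g^*}(k,QC_1L)$. Lemma 3(c), on the base ball, gives $w\in S_V(k,L')$.

If $k$ were not $L'$-critical, we would have $w\in S_V(k-C_2L',2L')$. Apply Lemma 3(a) at the thick points of $B_k\subset B_{k_0}$, and then (P1). This gives
$$|\nabla\Phi w|_k\ll e^{k-C_2L'+2C_1L'}|\Phi w|_k=e^{k-L'}|\Phi w|_k,$$
which contradicts (2).

### Step 3. $T(L)$ holds for every $L\ge L_0$

For sufficiently large $L$ we have $S_{\mathfrak g^*}(k_0,QL)=\mathfrak g^*$, so $T(L)$ holds. We use downward induction and assume $T(L')$ for all $L'>L$.

The space $S_{\mathfrak g^*}(\rho,QL)$ equals $\mathfrak g^*$ for large $\rho$. If it is proper, we can increase $\rho$ to a jump without changing it, and relations remain relations. So we may assume that $\rho$ is a jump of $S_{\mathfrak g^*}(\cdot,QL)$.

We claim that, for a constant $C_4$ **independent of $Q$**, every $(\rho,M)$-relation $F\subset\mathfrak g^*$ on $B_k$, with $M\ge L$ and $k\in[k_0,k_1]$, satisfies one of the following:

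- (i) $F$ is a $(\rho,C_4M)$-relation on the base ball.
- (ii) $F$ is strictly contained in a $(\rho,C_3M)$-relation on some $B_j$ with $k_0\le j\le k$.

By dimension, (ii) can occur at most $n^2$ times in succession. So the claim implies $T(L)$ with $Q=C_4C_3^{n^2}$.

To prove the claim, put $\psi=A_\rho w_F$. If $|\psi|_{k_0}\le2e^M$, then (i) holds. Otherwise let $i$ be the last index with $|\psi|_i>2e^M$. By (P3), $\psi$ moves at $i$ and $|\psi|_i\le e^{2M}$. Put $j=i-2C_3M$. If $j<k_0$, then (P2) gives (i); this determines $C_4$.

Suppose that $j\ge k_0$. We first show that $j$ is $M$-active. By $T(M+1)$, the space $F$ lies in $S_{\mathfrak g^*}(\rho,Q(M+1))$. Lemma 3(a) and (P1) give an integer $C_5=C_5(Q)$ such that
$$|\Phi w_F|_h\le|\psi|_h\ll e^{C_5M}|\Phi w_F|_h\qquad(k_0\le h\le k_1).\tag{5}$$
We require $R\ge2C_1^2Q+2C_3+C_5+1$. Take $h=i-(C_5+1)M$.

If $h<k_0$, then $j$ is within $RM$ of the $M$-critical integer $k_0$, so it is $M$-active.

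If $h\ge k_0$, then (2) and (5) give $|\Phi w_F|_h\gg e^{2M}$, whereas $|\Phi w_F|_k\le e^M$. By (P3) and the first inequality in (5), $\Phi w_F$ moves at some $i'\in[h,i]$, with $|\Phi w_F|_{i'}\le e^{2M}$. Now $w_F\in V_{\mathbb Z}$, and $T(2C_1M)$ is known. By Step 2, $i'$ is $2C_1^2QM$-critical. So $j$ is again $M$-active.

Test I was therefore issued at generation $j$, with level $M$ and this $\rho$. Since $F$ is a $(\rho,2M)$-relation on $B_i$, it lies in a $(\rho,C_3M)$-relation $F_1$ on $B_j$. By (2), $|\psi|_j\gg e^{2C_3M}$, so $F\ne F_1$. This is (ii).

### Step 4. Conclusion

Put $L^\dagger=C_1^2QL_0$, and require also $R\ge C_2C_1^2Q$.

Suppose $k_0\le j\le j'\le k_1$ and that $[j,j')$ contains no $L^\dagger$-critical integer. Then $m(B_j)\le2m(B_{j'})$. To see this, let $E$ attain $m(B_{j'})$ and put $b=|\Phi w_E|_{j'}\le1$. If $|\Phi w_E|_j>2b$, then (P3) and Step 2, with $L=L_0$, produce a critical integer in $[j,j')$.

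An $L^\dagger$-critical integer $j$ is $L_0$-active, so Test II gives
$$m(B_{j+RL_0})\ge e^{-\kappa L_0}m(B_j).$$
Since $RL_0\ge C_2L^\dagger$, this step passes beyond the covering interval that contains $j$. There are at most $N_0$ such intervals. Alternating the two estimates, and using that $m(B_k)$ is nonincreasing, we get
$$m(B_{k_1})\ge c_0\,2^{-N_0-1}e^{-L_0/8}.$$
For large $L_0$, chosen independently of $t$, this contradicts the definition of $k_1$. ∎

## 5. Proofs of Theorems A and B

Replacing $\phi$ by $\phi g$, where $x=g\mathbb Z^n$, preserves the hypotheses. So we take $x=\mathbb Z^n$. We work in a small closed ball $\Omega\subset U$ centred on $\mathcal K$, and take $t_0$ large and $B_{P_*}\subset\Omega$. Constants may now depend on $a,\phi,\Omega$ and $\theta$.

### Polynomial models

Let $(N_i)$ be a basis of $\mathfrak g$ consisting of nilpotent matrices. The polynomial map $\Pi(y)=\prod_i\exp(y_iN_i)$ is a local diffeomorphism at $0$. So on a small $\Omega$ we can write $\phi(s)=\Pi(y(s))g_0$. Define $\phi_P$ by replacing $y$ with its Taylor polynomial of degree $N-1$ at $x_P$, and put
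$$\Phi_{t,P}=e^{ta(x_P)}\phi_P .$$
On $B_P$, the difference $\phi_P-\phi$ and its first derivatives are $O(e^{-(N-1)\theta t})$. We choose $N$ with
$$(N-2)\theta\ge C(n)(1+\sup_\Omega\|a\|).$$
If $C(n)$ is large, such errors remain $o(1)$ after multiplication by the condition number of $e^{ta}$ in any representation used below. Also $t\|a(x_P)-a(s_0)\|=O(1)$ for $s_0\in B_P$.

Consequently, for $s_0,s\in B_P$ and $\rho\ge0$, the norms $\|u\|_s$ and $\|A_\rho(s)u\|$ change only by bounded factors when $\Phi_{t,P}$ is replaced by $e^{ta(s_0)}\phi$. In particular, the point produced by Theorem 4 lies in $\mathcal B(\mathbb Z^n)$. It remains to verify (H1) and (H2).

### Counting by convexity

**Proposition 5.** *Suppose that, uniformly for $s_0\in\Omega$ and large $t$,*
$$\sup_{|s-s_0|\le e^{-\theta t}}\|e^{ta(s_0)}\phi(s)w\|\gg\|w\|\qquad(w\in\textstyle\bigwedge V).\tag{6}$$
*Then (H1) and (H2) hold.*

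*Proof.* (H1) is immediate. For (H2), fix $s_0\in P_*$, and write $S^t$ for the spaces $S_V$ of $\Phi_{t,P_t(s_0)}$.

Let $W\subset V$ be rational. Compute $A_\rho w_W$ using $e^{ta(s_0)}\phi$. In a weight basis, its coordinates have the form $e^{\chi t-i\rho}f(s)$, where $i\ge0$, the function $f$ is independent of $t$ and $\rho$, and $\|f\|_{C^{N-1}}\ll\|w_W\|$. Put
$$H_W(t,\rho)=\max\big(\chi t-i\rho-\theta t|\beta|+\log|\partial^\beta f(s_0)|\big),$$
the maximum being over all coordinates and all $|\beta|\le N-2$. This function is convex in $(t,\rho)$ and nonincreasing in $\rho$. Moreover, $H_W(0,0)\le\log\|w_W\|+O(1)$.

The Taylor remainders on the base ball are $o(\|w_W\|)$. Hence (6) gives, for $t\ge t_0$ and $\rho\geq0$,
$$\log|A_\rho w_W|_{B_{P_t(s_0)}}=H_W(t,\rho)+O(1)\ge\log\|w_W\|-O(1).$$

Suppose $W$ is a $(k,L)$-relation on the base ball at time $t$, with $k\ge k_t$. Then both $H_W(t,k)$ and $H_W(0,0)$ are at most $L+O(1)$. By convexity, so is $H_W(t',kt'/t)$ for $t_0\le t'\le t$. Put $C_6=2C_2/\theta$. If $t-t'\ge C_6L$, then $kt'/t\le k-C_2L$, because $k/t\ge\theta/2$. Thus, for large $L$ and whenever both sides are defined,
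$$S^t(k,L)\subset S^{t'}(k-C_2L,2L)\qquad(t-t'\ge C_6L).\tag{7}$$

There are $O(L)$ times with $k_t\le k<k_t+C_2L$. Among the other times for which $k$ is $L$-critical, take a $C_6L$-separated set $t_1<\dots<t_r$. By (7) and the definition of criticality,
$$S^{t_i}(k,L)\not\subset\sum_{i'>i}S^{t_{i'}}(k,L)\quad\text{for every }i.$$
Hence $r\le\dim V$, which proves (H2). ∎

**Lemma 6.** *Suppose that each weight of $\bigwedge V$ has constant sign ($+$, $0$ or $-$) on $a(\Omega)$, that $\phi$ is $C^{\ell'+1}$, and that $J_{\ell'}$ is injective on $\bigwedge V$ at the centre of $\Omega$. After shrinking $\Omega$, (6) holds whenever $\theta\ell'$ is at most every positive weight on $a(\Omega)$.*

*Proof.* After shrinking, $\|J_{\ell'}(s_0)w\|\gg\|w\|$ on $\Omega$. If $\|\pi_0\phi(s_0)w\|\gg\|w\|$, we are done. Otherwise Taylor's formula gives
$$\sup_{B(s_0,r)}\|\pi_+\phi w\|\gg r^{\ell'}\|w\|$$
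for small $r$. Take $r=e^{-\theta t}$. ∎

### Passing to all representations

We use the quantitative form of Kempf's instability theorem, due to Shah and Yang [SY, Proposition 2.2], in the real form of Solan and Tamam [ST, Theorem 1.3].

*Let $G$ be a real semisimple algebraic group with maximal compact subgroup $K$. Let $v\ne0$ be a vector in a representation, with $0\in\overline{Gv}$. Then there are a Busemann function $\mathfrak b$ on $K\backslash G$ and $b>0$ such that*
$$\log\|gv\|\ge b\,\mathfrak b(Kg)-O(1)\qquad(g\in G).\tag{8}$$

For $\mathrm{SL}_n(\mathbb R)$, the usual formula for Busemann functions turns this into
$$\|gv\|\gg\prod_{j=1}^{n-1}\|gw_j\|^{b_j},\tag{9}$$
with $b_j\ge0$ and nonzero decomposable $w_j\in\bigwedge^j\mathbb R^n$.

**Proof of Theorem A.** Clearly condition (1) implies condition (2).

Suppose $v_1\wedge\dots\wedge v_j\ne0$ is contracted on an open set $U'$. Then $0<j<n$, so some unimodular lattice $x$ contains the $v_i$. By Minkowski's theorem, $\Phi_t(s)x$ diverges for all $s\in U'$. Thus condition (2) implies condition (3). If $a$ is constant, contraction is the analytic condition $(\pi_0+\pi_+)\phi(s)w=0$, which spreads from $U'$ to $U$. This gives the last sentence of the theorem.

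Now assume condition (3). We first show that no nonzero vector $v$ of any representation is contracted on an open set $U'\ne\varnothing$. If $v$ were, (9) would give, for each $s\in U'$, an index $j$ such that the exponential growth rate $\lambda_j(s)$ of $\|\Phi_t(s)w_j\|$ is negative. Each $\lambda_j$ is lower semicontinuous, being the largest weight of a nonvanishing coordinate. By Baire's theorem, one of the sets $\{\lambda_j\le-1/i\}$, $i\in\mathbb N$, has interior. This contradicts condition (3).

Put $\widetilde V=\bigwedge V$. Avoiding the zeros of finitely many nonzero analytic functions, choose an open ball $U_1$ meeting $\mathcal K$ on which all weights of $\bigwedge\widetilde V$ have constant sign. Let
$$V_0=\{v\in\widetilde V:\pi_+\phi(s)v=0\text{ for all }s\in U_1\}.$$
If $\pi_0\phi(s)|_{V_0}$ were noninjective for every $s\in U_1$, the top exterior power of $V_0$ would be contracted on $U_1$. So it is injective off a proper analytic subset, and hence at some $s_1\in\mathcal K\cap U_1$.

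By analyticity and finite dimensionality, there is $\ell'$ such that $V_0$ is the kernel of the $\ell'$-jet of $\pi_+\phi$ at $s_1$. Thus $J_{\ell'}(s_1)$ is injective on $\widetilde V$. Lemma 6, Proposition 5 and Theorem 4 give a point of $\mathcal B(\mathbb Z^n)\cap\mathcal K$. ∎

**Proof of Theorem B.** We may assume $a\ne0$. Let $\chi_-$ and $\chi_+$ be the least and greatest positive eigenvalues of $a$ on $\bigwedge V$. Put $\theta_1=\chi_-/\ell$ and $\ell'=\lceil\chi_+/\theta_1\rceil$, and require $N>\ell'$. Fix $s_0\in\mathcal K\cap U$, and let $D_t=B(s_0,e^{-\theta_1t})$.

Suppose $J_{\ell'}(s_0)v=0$ for some nonzero $v\in\bigwedge V$. By Taylor's formula, $\Phi_tv\to0$ uniformly on $D_t$. Take $w_j$ as in (9). Since $J_\ell(s_0)w_j\ne0$, the proof of Lemma 6 gives $\sup_{D_t}\|\Phi_tw_j\|\gg1$. On $D_t$, each $\Phi_tw_j$ differs by $o(1)$ from its Taylor polynomial of degree $\ell'$. By (P1), there is a point of $D_t$ at which all $\|\Phi_tw_j\|\gg1$. This contradicts (9).

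So $J_{\ell'}(s_0)$ is injective, and we conclude as in Theorem A. The parameters $\theta$ and $N$ depend only on $n$, $a$ and $\ell$. ∎

## 6. Proof of Theorem C

The coordinates of $\Phi_t(\cdot)w_E$ lie in a fixed finite-dimensional space of analytic functions on $U$. Hence $\tau$ is independent of $B$. If $\tau<0$, Minkowski's theorem shows that no trajectory is bounded.

Let $\tau>0$. On a small $\Omega$, jets of some fixed order $\ell$ are injective on this function space. Thus $\sup_{B(s_0,r)}|f|\gg r^\ell\sup_B|f|$ for its elements $f$ and for $s_0\in\Omega$. For small $\theta$ and large $t$, it follows that
$$|\Phi_{t,P}w_E|_{B_P}\ge e^{\tau t/2}\qquad(0\ne E\ne\mathbb R^n).\tag{10}$$
This gives (H1).

Consider the operator $(\partial_i\Phi_t\,\Phi_t^{-1})_i:V\to V^d$. In weight bases, each of its minors has the form $e^{\chi t}f(s)$, with $f$ analytic. We choose $\Omega$ to avoid the zeros of those $f$ that are not identically zero. The product of the $r$ largest singular values is comparable to the largest $r\times r$ minor. So the nonzero singular values are comparable to $e^{\lambda_1t},e^{\lambda_2t},\dots$, for finitely many constants $\lambda_r$, uniformly on $\Omega$. Replacing $\Phi_t$ by $\Phi=\Phi_{t,P}$ changes the singular values by $O(1)$ on $B_P$. They are then the singular values of $\delta_s$ on $(V,\|\cdot\|_s)$.

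We claim that if $k$ is $L$-critical at time $t$, then
$$t=O(L),\qquad\text{or}\qquad k=k_t+O(L),\qquad\text{or}\qquad k=\lambda_rt+O(L)\text{ for some }r.\tag{11}$$
Since $k\ge k_t$, the last alternative forces $\lambda_r\ge\theta/2$ or $t=O(L)$. Thus (11) implies (H2), and the theorem follows.

To prove (11), we may assume $k\ge k_t+C_2L$. Then some $(k,L)$-relation $W\subset V$ on the base ball is not a $(k-C_2L,2L)$-relation. Let $\sigma(s)$ be the operator norm of $\delta_s$ on $(W,\|\cdot\|_s)$. By Lemma 3(a), $\sigma\le e^{k+C_1L}$ at $L$-thick points. If $\sigma\le e^{k-C_2L}$ at all of them, (P1) would make $W$ a $(k-C_2L,2L)$-relation. So we can fix an $L$-thick point $s$ with
$$\sigma(s)=e^{k+O(L)}.$$

Let $H$ be the stabilizer of $w_W$, and let $\mathfrak h=\{X\in\mathfrak g:Xw_W=0\}$ be its Lie algebra. Let $\mathcal J$ be the radical of the unital matrix algebra generated by $\mathfrak h$. It is the kernel of the trace form on that algebra.

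*Case 1: $\mathcal J\ne0$.* Since $\mathcal J$ is nilpotent, $E=\mathcal J\mathbb R^n$ is a proper nonzero rational subspace. It is obtained equivariantly from $w_W$ by boundedly many products, spans and kernels. Reducing at any $L$-thick point $s'$ of the base ball and using Cramer's rule gives $\|w_E\|_{s'}\le e^{CL}$. By (P1) and (10), $t=O(L)$.

*Case 2: $\mathcal J=0$.* Then $H^\circ$ has a faithful semisimple representation, so it is reductive. Hence there is a projection $\varpi$ of $V$ onto $W$ commuting with $\mathfrak h$. Reduce at $s$. The conditions on $\varpi$ form a linear system with integer coefficients of size $e^{O(L)}$, so we may take $\|\varpi\|\le e^{O(L)}$.

By (P2), $\|\xi_i(s)w_W\|\le e^{k_t+O(L)}$. The integer matrix $X\mapsto Xw_W$ has size $e^{O(L)}$, so its nonzero singular values are at least $e^{-O(L)}$. Therefore $\xi_i(s)$ is within $e^{k_t+O(L)}$ of some $\xi_i'\in\mathfrak h$.

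The operator $(\xi_i')_i:V\to V^d$ is block diagonal for $V=W\oplus\ker\varpi$. So its norm on $W$ agrees with one of its singular values up to a factor $e^{O(L)}$. Unless $k=k_t+O(L)$, the perturbation from $\xi'$ to $\xi(s)$ is negligible compared with both numbers. In that case $\delta_s$ has a singular value $e^{k+O(L)}$, which gives the last alternative in (11). ∎

## 7. Proofs of the corollaries

**Proof of Corollary D.** Take $\phi=u_Y$. For a real subspace $E$, let $w_E$ be the wedge of any basis.

For parts (1) and (2), let $0<\dim E<n$. Choose a $p$-dimensional $E'$ that contains $E$ or is contained in it. The vector $u_Yw_{E'}$ is obtained from $u_Yw_E$ by wedging or contracting with a multivector depending polynomially on $Y$. Its coordinate indexed by $\{1,\dots,p\}$ is $D_{E'}(Y)$. So $D_{E'}(Y)$ is a combination, with polynomial coefficients, of those coordinates of $u_Yw_E$ whose index sets are contained in, or contain, $\{1,\dots,p\}$. All these coordinates have positive weight. Hence $\pi_+u_Yw_E$ vanishes to no higher order than $D_{E'}(Y)$. Theorems A and B apply.

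For part (3), put $j=\dim E$ and $r=\dim(I\ Y(s))E$. The growth rate of $\|\Phi_t(s)w_E\|$ is $r/p-(j-r)/q$. It is negative exactly when $r<pj/n$. Apply Theorem A.

For part (4), the vectors of $\bigwedge^j\mathbb R^n$ contracted on $U$ are those with $(\pi_0+\pi_+)u_Yw=0$ on the Zariski closure of the image. They form a rational subspace. If it were nonzero, it would contain a nonzero integer vector, and every $Y(s)$ would be singular. So Theorem A applies. ∎

**Proof of Corollary E.** We may assume that $\mathcal M=K\backslash G/\Gamma$ is noncompact and that $G$ is adjoint. By arithmeticity, after passing to finite index, $\Gamma$ preserves a lattice in $\operatorname{Lie}(G)$, and the adjoint representation gives a proper map $G/\Gamma\to X_{\dim G}$ (see, for example, [W2, Lemma 3.1]).

Locally the rays are $K\exp(tZ(s))g(s)$, with $Z$ and $g$ analytic and $\operatorname{ad}Z(s)$ symmetric. The number of distinct eigenvalues of $\operatorname{ad}Z$ is maximal off a proper analytic subset. So on some ball meeting $\mathcal K$ we can write $\operatorname{ad}Z=O^{-1}aO$, with $O$ orthogonal, $a$ diagonal, and both analytic. Put $\phi=O\operatorname{Ad}g$.

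Suppose that a nonzero vector were contracted on an open set. It would decay exponentially there. By (8), applied to $G$, a single Busemann function would have negative slope along all the corresponding rays. The asymptotic slope of the Busemann function of $\zeta$ along a ray with endpoint $\zeta'$ is $-\cos\angle_{\mathrm{Tits}}(\zeta,\zeta')$. So all these endpoints would lie at Tits distance less than $\pi/2$ from $\zeta$, contrary to the hypothesis. The proof of Theorem A therefore gives a bounded ray with parameter in $\mathcal K$. ∎

The full sphere of directions at a point satisfies the hypothesis. Indeed, the points of the chambers opposite to a chamber containing $\zeta$ are dense in the visual boundary, and lie at Tits distance at least $\pi/2$ from $\zeta$.
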